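\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}

\title{Screening and the Coulomb gap in the three-dimensional Efros model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Localized electrons with Coulomb repulsion are expected to screen charges and to open a gap in the density of states. Both predictions rest on heuristic arguments and simulations. We study them in the ground state of the three-dimensional Efros model, which has a fixed uniform background and independent Gaussian site energies. For every filling and every strength of disorder we prove that the density of states is at most $|E|^{1-o(1)}$ near the Fermi level. We also prove that the charge in a ball of radius $R$ has mean square $O(R^2)$, and that an inserted electron is screened on average. The main tool is a change of measure that hides a long-range shift of the disorder in the positions of deeply trapped electrons. The quadratic bound predicted by Efros and Shklovskii is not reached.
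\end{abstract}

\noindent\textbf{Keywords:} Coulomb glass $\cdot$ Coulomb gap $\cdot$ screening $\cdot$ hyperuniformity

\section{Introduction}

A Coulomb glass is a system of electrons that sit on sites with random energies and repel each other by Coulomb's law. It is the standard description of a disordered insulator at low temperature. Since the interaction has long range, the ground state is strongly correlated even when the disorder is not. The Coulomb gap and screening are the two most prominent consequences.

The Coulomb gap is the vanishing of the single-particle density of states $g(E)$ at the Fermi level. \citet{ES} observed that an empty site and an occupied site must be far apart if both have energy close to the Fermi level, and concluded that $g(E)\le CE^2$ in three dimensions. \citet{Efros} formulated the lattice model studied here and argued that the gap is even deeper at very low energies; see also \citet{ESS}. Simulations have given the exponents $2.6$ \citep{MRD} and $2.0$ \citep{GP}, and a mean-field theory was developed by \citet{MP}. For a history of the subject, see \citet{Shklovskii}.

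The stability argument is not a proof, because it neglects correlations between sites \citep[Section III]{MW}. In particular, it allows any number of low-energy sites to cluster if they are all empty or all occupied, and such clusters are seen numerically \citep{DLR}. Averaging over one site energy, as in \citet{Wegner}, shows that $g$ is bounded. We know of no published proof that $g$ vanishes in this model.

Screening is the suppression of large-scale charge fluctuations. \citet{MY} showed that the variance of the charge in a region grows like its surface in Coulomb systems whose correlations decay fast enough. This is the strongest form of hyperuniformity in the sense of \citet{TS}. No such decay of correlations is known for a glassy ground state.

We prove a power-law gap and surface-order charge fluctuations with no assumption on correlations. Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:shift} develops the change of measure, and section~\ref{sec:count} uses it to count low-energy sites. Section~\ref{sec:end} discusses what remains open.

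\section{Model and results}\label{sec:model}

\subsection{Framework}

Let $\Lambda=\{1,\dots,\ell\}^3$. Fix a background charge $\nu\in(0,1)$ and a disorder strength $W>0$, and let the site energies $\varepsilon_x$, $x\in\Lambda$, be independent $N(0,W^2)$ variables. Put $K_{xy}=1/|x-y|$ for $x\ne y$ and $K_{xx}=0$. The energy of $n\in\{0,1\}^\Lambda$ is
\[
H(n)=\sum_x\varepsilon_xn_x+\frac12\sum_{x,y}K_{xy}(n_x-\nu)(n_y-\nu).
\]
The \emph{ground state} is the almost surely unique minimizer of $H$. The \emph{potential} and the \emph{single-particle energy} at $x$ are
\[
\Phi_x(n)=\sum_yK_{xy}(n_y-\nu),\qquad E_x(n)=\varepsilon_x+\Phi_x(n).
\]
When $n$ is omitted we mean the ground state. There, occupied sites have $E_x\le0$, empty sites have $E_x\ge0$, and changing $n_x$ alone costs exactly $|E_x|$. The Fermi level is therefore $0$. We call $x$ \emph{$t$-soft} if $|E_x|\le t$.

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for Euclidean inner products and norms, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Positive constants $c,C$ may change from line to line. They may depend on $\nu$, $W$ and the auxiliary parameters $\gamma,\delta,\sigma$ below, and on nothing else.

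\subsection{The Coulomb gap}

Let $N_\ell(t)=\ell^{-3}\sum_x\Prob(|E_x|\le t)$. The \emph{density of states} $g_\ell$ is the average over $x$ of the probability density of $E_x$.

\begin{theorem}\label{thm:gap}
For every $\nu\in(0,1)$, $W>0$ and $\gamma>0$ there is a constant $C$ such that, for $0<t\le1$ and $0<|E|\le1/2$,
\[
\limsup_{\ell\to\infty}N_\ell(t)\le Ct^{2-\gamma},\qquad
\limsup_{\ell\to\infty}g_\ell(E)\le C|E|^{1-\gamma}.
\]
\end{theorem}

The proof uses a gate that raises or lowers the energies in a cube. If the cube contains a $t$-soft site, a change of order $t$ in the gate voltage moves at least a fixed amount of charge. Screening limits the total charge that the gate can move, so such voltages are rare. With several gates, one shows that several cubes are rarely soft together, and this rules out clusters. The difficulty is that the model has no gate. We have to show that a gate can be switched on without changing probabilities too much.

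\subsection{Screening}

Let $Q_y$ be the closed unit cube centred at $y$, and let $\Omega=\bigcup_{y\in\Lambda}Q_y$. A \emph{bulk point} is a point of $\Omega$ at distance at least $\sqrt\ell$ from its complement.

\begin{theorem}\label{thm:screen}
\textup{(i)} For every $R\ge1$, the ground state satisfies
\[
\limsup_{\ell\to\infty}\ \frac1{\ell^3}\int_{\R^3}\E\Big(\sum_{y\in\Lambda:\,|y-x|\le R}(n_y-\nu)\Big)^2dx\le CR^2 .
\]
\textup{(ii)} For all large $\ell$, every bulk site $x$ and every $h>0$,
\[
\sum_{y\in\Lambda}\big(\E[\Phi_x\mid\varepsilon_y\le-h]-\E[\Phi_x\mid\varepsilon_y\ge h]\big)^2\le\frac{C}{\Prob(\varepsilon_x\ge h)}.
\]
\end{theorem}

Independent occupations would give the order $R^3$ in (i). Part (ii) compares a site that traps an electron with a site that repels it. Without screening, the difference in potential would be of order $1/|x-y|$, and the sum would be of order $\ell$.

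Both theorems rely on a bound for the potential. Let $\rho_n$ equal $n_y-\nu$ on $Q_y$ and zero outside $\Omega$, and set
\[
U_n(x)=\int\frac{\rho_n(x')}{|x-x'|}\,dx',\qquad\text{so that}\qquad \Delta U_n=-4\pi\rho_n .
\]
Call $n$ \emph{almost stable} if $E_y(n)\le1$ at its occupied sites and $E_y(n)\ge-1$ at its empty sites. Let $U^*(x)$ be the maximum of $|U_n(x)|$ over all almost stable $n$.

\begin{prop}\label{prop:potential}
For all $n$ and $y\in\Lambda$ we have $|U_n(y)-\Phi_y(n)|\le C$. For all large $\ell$, all bulk points $x$ and all $M\ge1$,
\[
\Prob(U^*(x)>M)\le Ce^{-cM^3}+Ce^{-c\ell},\qquad \E\,U^*(x)^2\le C .
\]
\end{prop}

The appendix contains the proofs of Proposition~\ref{prop:potential} and Theorem~\ref{thm:screen}. The exponent $3$ matters: the potential has lighter tails than the site energies. A site whose energy is unusually large in absolute value therefore has an occupation that the other electrons cannot affect.

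\section{Shifting the disorder}\label{sec:shift}

\subsection{Deep sites}

Fix $0<\sigma\le W/\sqrt2$ and write $\varepsilon=\varepsilon'+\varepsilon''$, where all coordinates of $\varepsilon'$ and $\varepsilon''$ are independent centred Gaussians, with variances $\sigma^2$ and $W^2-\sigma^2$ respectively. Given $\Gamma\subset\Lambda$ and $M\ge1$, define the set of \emph{deep sites}
\[
D=\{y\in\Gamma:|\varepsilon''_y|>3M\},\qquad
\theta=\Prob(|\varepsilon''_y|>3M)\ge ce^{-10M^2/W^2}.
\]
Let $z_y=1$ if $y\in D$ and $\varepsilon''_y<0$, and $z_y=0$ otherwise. Given $D$, $\varepsilon'$ and the values of $\varepsilon''$ off $D$, the variables $z_y$, $y\in D$, are independent fair bits.

The \emph{frozen model} minimizes $H$ subject to $n=z$ on $D$. Up to an additive constant, its energy depends on the disorder only through
\[
\xi=\big(D,\ \varepsilon''|_{\Lambda\setminus D},\ \varepsilon'+Kz\big).
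\]
For $w\in\R^\Lambda$, write $\xi+w$ for the result of adding $w$ to the last component. In the frozen model this is the same as adding $\langle w,n\rangle$ to $H$.

\subsection{The cost of a shift}

Let $e_1$ be the first coordinate vector. The potential of a dipole at $y$ is
\[
v_y=K(1_{\{y\}}-1_{\{y+e_1\}})\in\R^\Lambda .
\]
Since $v_y(y)=-1$ and $|v_y(x)|\le C(1+|x-y|)^{-2}$, we have
\begin{equation}\label{eq:dipole}
1\le|v_y|\le C,\qquad |\langle v_y,v_{y'}\rangle|\le\frac{C}{1+|y-y'|}.
\end{equation}
Let $B'$ be a lattice cube of side $r$ with $B'\cup(B'+e_1)\subset\Gamma$. The \emph{gate} on $B'$ is
\begin{equation}\label{eq:gate}
w=\frac1r\sum_{y\in B'}v_y=\frac1rK(1_F-1_{F+re_1}),
\end{equation}
where $F$ is the face of $B'$ with the smallest first coordinate.

The Gaussian score for a shift by $w$ is $\langle w,\varepsilon'\rangle/\sigma^2$, which is of order $r^{3/2}$. The next proposition shows that most of this score cannot be seen from $\xi$. From now on $k=13$.

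\begin{prop}\label{prop:score}
There is a random variable $T$ with $\|T\|_k\le C\theta^{-2}r^{1/2}$ such that, for every bounded measurable $f$,
\[
\E[f(\xi)\,T]=\E\big[f(\xi)\langle w,\varepsilon'\rangle/\sigma^2\big].
\]
\end{prop}

The proof adds to the score terms that are orthogonal to all functions of $\xi$. They cancel its low Hermite coefficients, after which the correlations become summable, as in \citet{BM}.

We use two standard inequalities, valid for $2\le p<\infty$. The Marcinkiewicz--Zygmund inequality states that $\|\sum X_i\|_p\le C_p\|(\sum X_i^2)^{1/2}\|_p$ for independent centred $X_i$. The Gaussian Poincar\'e inequality states that
\begin{equation}\label{eq:poincare}
\big\|\,|S(Z)-\E S(Z)|\,\big\|_p\le C_p\big\|\,|\nabla S(Z)|\,\big\|_p
\end{equation}
for a standard Gaussian vector $Z$ and a smooth map $S$ into a Euclidean space, with $C_p$ independent of the dimensions \citep{Pisier}. Tensors carry the Hilbert--Schmidt norm.

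\begin{proof}
Fix $y\in B'$ and write $y'=y+e_1$. Put
\[
a=a_y=|v_y|/\sigma,\qquad G=G_y=\frac{\langle v_y,\varepsilon'\rangle}{\sigma|v_y|}.
\]
Then $G$ is standard normal and $\langle v_y,\varepsilon'\rangle/\sigma^2=aG$. Define
\[
h(u)=1-\frac{au}2+\frac{a^2(u^2-1)}{12},\qquad h^*(u)=h(u-a)\,e^{au-a^2/2},
\]
\[
Y_y=1_{\{y,y'\in D\}}\big[z_y(1-z_{y'})\,h(G)-z_{y'}(1-z_y)\,h^*(G)\big].
\]

We first show that $\E[f(\xi)Y_y]=0$. Condition on $D\supset\{y,y'\}$, on $\varepsilon''$ off $D$, and on $z$ off $\{y,y'\}$. If $(z_y,z_{y'})=(0,1)$, then $f(\xi)=f_0(\varepsilon')$ for some function $f_0$. If $(z_y,z_{y'})=(1,0)$, then $f(\xi)=f_0(\varepsilon'+v_y)$. The two cases are equally likely, and a Gaussian change of variables gives
\[
\E[f_0(\varepsilon'+v_y)\,h(G)]=\E[f_0(\varepsilon')\,h^*(G)].
\]
This proves the claim. Hence the required identity holds for
\[
T=\frac1r\sum_{y\in B'}\big(a_yG_y+4\theta^{-2}Y_y\big).
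\]

To bound $T$, let $\chi_y(u)=au+h(u)-h^*(u)$. As $\E[Y_y\mid\varepsilon']=\theta^2(h(G)-h^*(G))/4$,
\begin{equation}\label{eq:split}
rT=\sum_{y\in B'}\chi_y(G_y)+4\theta^{-2}\sum_{y\in B'}\big(Y_y-\E[Y_y\mid\varepsilon']\big).
\end{equation}
Divide the second sum into two according to the parity of the first coordinate of $y$. Given $\varepsilon'$, each part has independent centred terms. By \eqref{eq:dipole}, $\|Y_y\|_k\le C$. The Marcinkiewicz--Zygmund inequality, applied conditionally, and Minkowski's inequality bound the $L^k$ norm of this sum by $Cr^{3/2}$.

For the first sum, direct computation gives $\E h(G+\lambda)=1-a\lambda/2+a^2\lambda^2/12$ and $\E h^*(G+\lambda)=e^{a\lambda}\,\E h(G+\lambda)$. Therefore
\[
\E\chi_y(G+\lambda)=a\lambda-(e^{a\lambda}-1)\Big(1-\frac{a\lambda}2+\frac{a^2\lambda^2}{12}\Big)=O(\lambda^5),
\]
and $\E\chi_y^{(i)}(G)=0$ for $i=0,1,2,3$.

Regard $S=\sum_y\chi_y(G_y)$ as a function of $Z=\varepsilon'/\sigma$, and let $u_y=v_y/|v_y|$. Then
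\[
\nabla^iS=\sum_y\chi_y^{(i)}(G_y)\,u_y^{\otimes i}
\]
has mean zero for $i\le3$. Four applications of \eqref{eq:poincare} give $\|S\|_k\le C\|\,|\nabla^4S|\,\|_k$. By \eqref{eq:dipole} we have $\sum_{\tilde y}\langle u_y,u_{\tilde y}\rangle^4\le C$, so
\[
|\nabla^4S|^2=\sum_{y,\tilde y}\chi_y^{(4)}(G_y)\chi_{\tilde y}^{(4)}(G_{\tilde y})\langle u_y,u_{\tilde y}\rangle^4\le C\sum_y\chi_y^{(4)}(G_y)^2 .
\]
Each $\chi_y^{(4)}(G_y)$ has $L^k$ norm at most $C$. Hence $\|S\|_k\le Cr^{3/2}$, and \eqref{eq:split} completes the proof.
\end{proof}

\begin{prop}\label{prop:shift}
Let $w_1,\dots,w_k$ be gates on cubes of side $r$. For a measurable set $\mathcal A$ and $s\in\R^k$, let $P(s)=\Prob(\xi+\sum_js_jw_j\in\mathcal A)$. There is a constant $C_1$ such that
\[
|P(s)^{1/k}-P(0)^{1/k}|\le C_1\theta^{-2}r^{1/2}\max_j|s_j| .
\]
\end{prop}

\begin{proof}
Let $w=\sum s_jw_j$ and $T=\sum s_jT_j$, with $T_j$ from Proposition~\ref{prop:score}. Since $\varepsilon'$ is Gaussian, $P$ is smooth, and it is either positive everywhere or identically zero. Moreover,
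\[
\frac{d}{d\tau}P(\tau s)=\E\big[1_{\mathcal A}(\xi+\tau w)\langle w,\varepsilon'\rangle/\sigma^2\big]=\E[1_{\mathcal A}(\xi+\tau w)\,T].
\]
By H\"older's inequality this is at most $P(\tau s)^{1-1/k}\|T\|_k$ in absolute value. Integrate the resulting bound on the derivative of $P(\tau s)^{1/k}$ over $[0,1]$.
\end{proof}

\section{Counting soft sites}\label{sec:count}

\subsection{Several cubes at once}

We now bound the probability that $k$ separated cubes all contain a soft site. This bound plays the part that the estimate of \citet{Minami} plays for random operators. Its deterministic ingredient is a version of Alexandrov's argument for the gradient map of a concave function.

\begin{prop}\label{prop:convex}
Let $H$ be a real function on a finite set, let $q$ map that set to $\R^k$, and put $H_s=H+\langle s,q\rangle$. Let $t>0$ and $R\ge b>0$. Let $\mathcal B$ be a measurable set of $s\in\R^k$ for each of which the convex hull of
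\[
\{q(n):H_s(n)\le\min H_s+t\}
\]
contains a closed ball of radius $b$ with centre in $[-R,R]^k$. Then $\mathcal B$ has volume at most $C(Rt/b^2)^k$.
\end{prop}

\begin{proof}
If $u$ lies in the hull at $s$, then $\min H_{s'}\le\min H_s+t+\langle u,s'-s\rangle$ for every $s'$. Adding the same inequality for a point $u'$ in the hull at $s'$ gives
\[
\langle u-u',s-s'\rangle\le2t .
\]
Suppose the centres $u_0,u_0'$ belonging to distinct $s,s'\in\mathcal B$ are within distance $b$. Take $u=u_0+be$ and $u'=u_0'-be$, where $e=(s-s')/|s-s'|$. Then $|s-s'|\le2t/b$. It remains to cover $[-R,R]^k$ by $C(R/b)^k$ sets of diameter $b$.
\end{proof}

Fix $\delta\in(0,1/3)$. For small $t$, let $L$ be the largest power of two with $L\le t^{-2/3+2\delta}$. A lattice cube is \emph{interior} if all points within distance $4L$ of it are bulk points.

\begin{prop}\label{prop:cubes}
There is an absolute integer $A$ with the following property. Let $t$ be small enough, and let $\ell$ be large enough depending on $t$. If $B_1,\dots,B_k$ are interior cubes of side $r\le L$ at mutual distance at least $Ar$, then
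\[
\Prob(\text{every $B_j$ contains a $t$-soft site})\le C(r/L)^{k/2}.
\]
\end{prop}

\begin{proof}
\emph{The gates.} Let $B_j'=B_j+2re_1$, and let $w_j$ be the gate on $B_j'$, with face $F_j$. Let $\Gamma$ be the union of the sets $B_j'\cup(B_j'+e_1)$. For $A>3$ it is disjoint from all $B_i$.

For $x\in B_j$ and $y\in F_j$ we have $|y-x|\le\sqrt6\,r$ and $|y+re_1-x|^2\ge|y-x|^2+r^2$. Hence $K_{x,y}-K_{x,y+re_1}\ge c/r$. By \eqref{eq:gate}, with absolute constants,
\begin{equation}\label{eq:dominant}
w_j\ge c\ \text{on }B_j,\qquad |w_j|\le\frac1{A-3}\ \text{on }B_i\ (i\ne j),\qquad |w_j|\le C\ \text{on }\Lambda .
\end{equation}
Choose $A$ large. By diagonal dominance, the matrix $(w_j(x_i))_{i,j}$ then has a uniformly bounded inverse for all choices of $x_i\in B_i$. Put
\[
q_j(n)=\langle w_j,n-\nu\rangle=\frac1r\sum_{y\in F_j}\big(\Phi_y(n)-\Phi_{y+re_1}(n)\big),\qquad H_s=H+\langle s,q\rangle .
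\]

\emph{A good event.} In the construction of section~\ref{sec:shift}, take
\[
M^2=\frac{\delta W^2}{10}\log\frac1t,\qquad \sigma^2=\frac{\delta W^2}{20(k+3)}.
\]
Then $\theta\ge ct^\delta$ and $\Prob(|\varepsilon_y'|>M)\le2t^{k+3}$. Let $\mathcal G$ be the event that $|\varepsilon'_y|\le M$ and $|\Phi_y(n)|\le M$ for all $y\in\Gamma$ and all almost stable $n$. The set $\Gamma$ has at most $2kt^{-2}$ sites, and $e^{-cM^3}$ decays faster than every power of $t$. By Proposition~\ref{prop:potential},
\[
\Prob(\mathcal G^c)\le t^k
\]
for small $t$ and large $\ell$.

Suppose that $\mathcal G$ holds and that $|\sum s_jw_j|\le1$ pointwise. Every minimizer $n$ of $H_s$ is almost stable. At a deep site $y$, the term $\varepsilon_y''$ exceeds $3M$ in absolute value, while the other terms of the single-particle energy for $H_s$ add up to at most $2M+1\le3M$. So $n=z$ on $D$. Thus $H_s$ has the same minimizers as its frozen version.

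Let $\mathcal A$ be the set of values of $\xi$ for which the frozen model has a minimizer with a $t$-soft site in every $B_j$, and define $P(s)$ as in Proposition~\ref{prop:shift}. The probability to be bounded is at most $P(0)+t^k$.

\emph{Few gate voltages are bad.} For a realization in $\mathcal G$, consider $s$ as above with $\xi+\sum s_jw_j\in\mathcal A$. There is a minimizer $n$ of $H_s$, and there are sites $x_i\in B_i$, such that changing any one $n_{x_i}$ costs at most $t$. This change adds the vector $\pm(w_j(x_i))_j$ to $q(n)$.

By \eqref{eq:dominant} and the choice of $A$, the point $q(n)$ and these $k$ neighbours span a simplex of diameter at most $C$ that contains a ball of radius $c$. Also $|q_j(n)|\le2rM$. By Proposition~\ref{prop:convex}, the set of such $s$ has volume at most $C(rMt)^k$.

\emph{Averaging.} We may assume $P(0)\ge2^{k+1}t^k$, since otherwise the claim holds. Set
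\[
\eta=\frac{\theta^2P(0)^{1/k}}{2C_1r^{1/2}},
\]
enlarging $C_1$ if necessary so that $|\sum s_jw_j|\le1$ for $s\in[-\eta,\eta]^k$. Proposition~\ref{prop:shift} gives $P(s)\ge2^{-k}P(0)$ on this cube. Integrating over it,
\[
\eta^kP(0)\le C(rMt)^k+(2\eta)^kt^k .
\]
The last term is at most half of the left side. Since $\theta^{-2}M\le Ct^{-3\delta}$ and $t^{1-3\delta}\le L^{-3/2}$, we obtain
\[
P(0)^2\le C\big(\theta^{-2}Mr^{3/2}t\big)^k\le C(r/L)^{3k/2}.
\]
This implies the stated bound.
\end{proof}

\subsection{From cubes to sites}

A bound of this form for one fixed $k$ is enough to exclude large clusters.

\begin{prop}\label{prop:cluster}
Let $S$ be a random subset of a lattice cube of side $L=2^m$. Suppose that, for every dyadic $r\le L$, any $k=13$ dyadic subcubes of side $r$ at mutual distance at least $Ar$ all meet $S$ with probability at most $C(r/L)^{k/2}$. Then $\E|S|\le C'(1+m)^{C'}$, where $C'$ depends only on $A$ and $C$.
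\end{prop}

\begin{proof}
Define $m_0=0$ and $m_{j+1}=\min(m,\,m_j+1+\lfloor m_j/12\rfloor)$. The sequence reaches $m$ after $O(\log(2+m))$ steps. A \emph{level-$j$ cube} is a dyadic cube of side $L2^{-m_j}$. Let $Z_j$ count the level-$j$ cubes that meet $S$.

Put $b=(k-1)(2A+3)^3$. Call a level-$j$ cube \emph{crowded} if more than $b$ of its level-$(j+1)$ subcubes meet $S$. A greedy choice then finds $k$ of them with the required separation. A level-$j$ cube has at most $8\cdot2^{m_j/4}$ such subcubes, so it is crowded with probability at most
\[
(8\cdot2^{m_j/4})^k\,C2^{-km_j/2}=8^kC\,2^{-13m_j/4}.
\]
There are at most $8\cdot2^{13m_j/4}$ cubes of level $j+1$ in all. Counting separately those with a crowded parent gives
\[
\E Z_{j+1}\le b\,\E Z_j+8^{k+1}C .
\]
Now iterate, starting from $Z_0\le1$. At the last level $Z_j=|S|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
It suffices to treat small $t$. All but $o(\ell^3)$ sites of $\Lambda$ can be covered by disjoint interior cubes of side $L$. Apply Propositions~\ref{prop:cubes} and~\ref{prop:cluster} to the $t$-soft sites in each of them. This gives
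\[
\limsup_{\ell\to\infty}N_\ell(t)\le CL^{-3}(1+\log L)^C\le Ct^{2-6\delta}\big(\log(1/t)\big)^C .
\]
Taking $6\delta<\gamma$ proves the first bound.

For the second, condition on all site energies except $\varepsilon_x$. When $\varepsilon_x$ is above a threshold, $x$ is empty and the ground state does not depend on $\varepsilon_x$. Let $\Phi^0$ be its potential at $x$. Below the threshold, $E_x\le0$. So the conditional density of $E_x$ at $E>0$ is
\[
\phi(E-\Phi^0)\,1_{\{E>p\}},
\]
where $p\ge0$ does not depend on $E$ and $\phi$ is the $N(0,W^2)$ density.

Let $0<E\le1/2$. If $|\Phi^0|\le1/E$, then $\phi(E-\Phi^0)\le C\phi(u-\Phi^0)$ for all $u\in[E,2E]$. Otherwise $\phi(E-\Phi^0)\le Ce^{-c/E^2}$. Averaging gives
\[
g_\ell(E)\le CN_\ell(2E)/E+Ce^{-c/E^2},
\]
and the second bound follows from the first. Negative $E$ are treated in the same way.
\end{proof}

\section{Concluding remarks}\label{sec:end}

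We have shown that the three-dimensional Efros model has a power-law Coulomb gap and surface-order charge fluctuations. The only randomness used is that of the site energies, and no parameter needs to be small or large.

Theorem~\ref{thm:gap} falls short of the bound $g(E)\le CE^2$. The loss can be located in the last display of the proof of Proposition~\ref{prop:cubes}. Apart from $\theta$ and $M$, the factor $r^{3/2}$ there is the product of the charge $r$ that a gate may move and the norm $r^{1/2}$ of its score. The quadratic law corresponds to replacing this product by $r$. That would require either a smaller score or a proof that the averaged potential is small, and not merely bounded.

The score of section~\ref{sec:shift} moves trapped electrons by one lattice step. Moves over long distances might reduce it further. Their potentials have large Euclidean norm, however, so the Gaussian change of variables used here no longer gives bounded moments.

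\section*{Appendix}

Maximum principles for Coulomb minimizers go back to an unpublished argument of Lieb; see \citet{RS}. We combine one with a quadratic barrier.

\begin{proof}[Proof of Proposition~\ref{prop:potential}]
Expand $\int_{Q_y}|x-x'|^{-1}dx'$ about $y$. The odd terms vanish by symmetry, and the second-order term vanishes by harmonicity. So the integral equals $|x-y|^{-1}+O(|x-y|^{-5})$. The error is summable, which proves the first claim.

We shall use the following fact.
\begin{quote}
$(*)$ If $f$ attains its global maximum at $p$ and $|\Delta f|\le C$, then $f\ge f(p)-C'$ within distance $2$ of $p$.
\end{quote}
To see this, write $f$ on the ball of radius $4$ as a harmonic function plus a bounded Newtonian potential, and apply Harnack's inequality.

Let $n$ be almost stable and write $U=U_n$. We bound $U$ from above. The lower bound follows on replacing $(n,\nu,\varepsilon)$ by $(1-n,1-\nu,-\varepsilon)$.

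The function $U$ tends to zero at infinity and is subharmonic off the occupied cubes. If its supremum is positive, it is therefore attained in an occupied cube $Q_y$. There $\Phi_y(n)\le1-\varepsilon_y$, so $(*)$ gives
\[
\sup U\le\max_y|\varepsilon_y|+C .
\]
Outside an event of probability $Ce^{-c\ell}$ we have $\max_y|\varepsilon_y|\le\sqrt\ell$, and we assume this from now on.

Fix a bulk point $x$ and $h>0$. Define
\[
b(x')=\nu|x'-x|^2,\qquad J=\{y\in\Lambda:\varepsilon_y<-h-b(y)\}.
\]
Let $V$ be the Newtonian potential of the indicator of $\bigcup_{y\in J}Q_y$, so that $0\le V\le C|J|$. The function $f=U-b-V$ has bounded Laplacian and attains its global maximum at some point $p$. We claim that $f(p)\le h+C_2$ for a constant $C_2$.

If $p$ is within distance $4$ of the complement of $\Omega$, then $b(p)\ge\nu(\sqrt\ell-4)^2\ge\sup U$ for large $\ell$. In this case $f(p)\le0$.

Otherwise, suppose $f(p)>h+C_2$ with $C_2$ large. By $(*)$, every site $y$ within distance $2$ of $p$ has $\Phi_y(n)>h+b(y)+1$. If such a site is occupied, almost stability forces $y\in J$. Thus, almost everywhere on the unit ball around $p$,
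\[
\Delta f=-4\pi\rho_n-6\nu-\Delta V\ge(4\pi-6)\nu>0 .
\]
This is impossible around a maximum, and the claim follows.

We conclude that $U(x)=f(x)+V(x)\le h+C(1+|J|)$, where $J$ does not depend on $n$. The size of $J$ is a sum of independent indicators with mean at most $Ce^{-h^2/(2W^2)}$. Hence, for integers $j\ge1$,
\[
\Prob(|J|\ge j)\le\big(Ce^{-h^2/(2W^2)}\big)^j .
\]
Taking $h=M/2$ and $j=\lfloor cM\rfloor$ proves the tail bound for large $M$, and hence for all $M\ge1$. The second moment bound follows because $|U|\le C\ell^2$ always holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:screen}]
(i) Let $I$ be the indicator of the ball of radius $R$ about the origin. Its Fourier transform is
\[
\hat I(\omega)=4\pi|\omega|^{-3}\big(\sin R|\omega|-R|\omega|\cos R|\omega|\big),
\qquad\text{so}\qquad |\omega|^2|\hat I(\omega)|\le8\pi R .
\]
With $I_1=I-I*1_{Q_0}$, the charge in the ball around $x$ equals
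\[
(I*\rho_n)(x)+\sum_y(n_y-\nu)I_1(x-y).
\]

We have $|\hat I_1(\omega)|\le CR\min(1,|\omega|^{-2})$, and hence $\sum_{m\in\mathbb Z^3}|\hat I_1(\omega+2\pi m)|^2\le CR^2$ for every $\omega$. By Plancherel's theorem, the square of the second term has integral at most $CR^2\ell^3$.

For the first term, let $\tilde U$ equal $U_n$ at bulk points and zero elsewhere. Let $\Omega'$ be the set of points at distance more than $\sqrt\ell+R+1$ from the complement of $\Omega$. On $\Omega'$ we have $I*\rho_n=-(4\pi)^{-1}I*\Delta\tilde U$. By Plancherel's theorem and Proposition~\ref{prop:potential},
\[
\E\int_{\Omega'}(I*\rho_n)^2\le4R^2\,\E\int\tilde U^2\le CR^2\ell^3 .
\]
Outside $\Omega'$ the first term is bounded by $CR^3$ and vanishes off a set of volume $o(\ell^3)$. This proves (i).

(ii) Let $p=\Prob(\varepsilon_x\ge h)$. The variables $(1_{\{\varepsilon_y\le-h\}}-1_{\{\varepsilon_y\ge h\}})/\sqrt{2p}$, $y\in\Lambda$, are orthonormal. By Bessel's inequality, the sum in (ii) is at most $2\,\E\Phi_x^2/p$. Now apply Proposition~\ref{prop:potential}.
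\end{proof}

\end{document}
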